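\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\g{{\bf g}}
\def\m{{\bf m}}
\def\D{{\bf D}}
\def\R{{\bf R}}
\def\M{{\bf M}}
\def\Ric{{\bf Ric}}
\def\RRR{{\mathbb R}}
\def\Lie{{\mathcal L}}
\def\Lieh{\widehat{\mathcal L}}
\def\MM{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\EE{{\mathcal E}}
\def\GG{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\II{{\mathcal I}}
\def\JJ{{\mathcal J}}
\def\Ac{{\mathcal A}}
\def\Sc{{\mathcal S}}
\def\pr{\partial}
\def\la{\lambda}
\def\si{\sigma}
\def\ka{\kappa}
\def\ep{\epsilon}
\def\ve{\varepsilon}
\def\dv{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Stationarity of non-radiating space-times]{On the stationarity of non-radiating solutions of the Einstein vacuum equations}
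\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a vacuum space-time which is defined outside a world tube, and is asymptotically flat uniformly for all times, is stationary outside a larger tube. We need only the decay rate used to define the ADM mass, for finitely many derivatives. There is no assumption of periodicity, analyticity or smallness, and no asymptotic expansion. We deduce that a spatially confined system with constant Bondi mass has a stationary exterior, without assuming that null infinity is smooth. We also deduce that the field of a confined system which does radiate becomes stationary, outside a fixed radius, as time tends to infinity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The subject of this paper is the link between gravitational radiation and stationarity for isolated systems. The problem goes back to Papapetrou \cite{Pa1}, \cite{Pa2}, and can be put in the following form.

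\textit{A gravitating system remains inside a spatially bounded world tube, outside of which the space-time is vacuum and asymptotically flat. If the system does not radiate, must its exterior field be stationary? If it does radiate, must the exterior field become stationary in the course of time?}

A positive answer is part of the standard picture of the final state, see \cite[Section 9.3]{HE}. It is the reason why the uniqueness theorems for stationary black holes, recently established for smooth metrics in \cite{Ra} and \cite{HLLZ}, are thought to describe the outcome of the evolution. The usual justification is that only a finite amount of energy can be radiated. This, however, controls a single coefficient of the metric at null infinity, and gives no direct information at any finite distance.

The known results concern the first question, and all of them assume an expansion of infinite order. Gibbons--Stewart \cite{GS} and Bi\v c\'ak--Scholtz--Tod \cite{BST} considered time-periodic metrics which are analytic up to null infinity. The strongest theorems, to our knowledge, are those of Alexakis and Schlue \cite{AS}, who replaced analyticity by the Carleman estimates of \cite{ASS}; see \cite{To} for the Einstein--Maxwell equations. They prove stationarity near infinity, for metrics which agree to leading order with a Kerr metric of positive mass, in two cases. In the first, the metric is time-periodic and has a full expansion in powers of $1/r$ at spatial infinity. In the second, the metric is non-radiating and has full expansions at both null infinities, all of whose coefficients have finite limits at spatial infinity. In both cases the expansions are used to build, term by term, a vector-field which is Killing to infinite order. As noted in \cite{AS}, such regularity of null infinity is not expected in general. It is also poorly suited to the second question, since the limits of a radiating solution inherit only those bounds which hold uniformly in time.

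\medskip
We show here that the expansions can be dispensed with. Let $\M_R=\RRR\times\{x\in\RRR^3:|x|>R\}$, with coordinates $(t,x)$, let $r=|x|$, and let $\m$ be the Minkowski metric. We write $\phi=O_k(r^{-\beta})$ if $\phi\in C^k$ and $|\pr^j\phi|\leq Cr^{-\beta-j}$ for $0\le j\leq k$. Here $\pr$ stands for all four coordinate derivatives, and $C$ is \emph{independent of $t$}. We write $O$ for $O_0$, and measure tensors by their components in these coordinates.

\begin{definition}\label{defAF}
A smooth Lorentz metric $\g$ in $\M_{R_0}$ is uniformly asymptotically flat if there are $\si\in(1/2,1]$ and $A\geq1$ such that
\begin{equation}\label{AF}
\sum_{j=0}^{10}r^{\si+j}|\pr^j(\g-\m)|\leq A\qquad\text{ in }\M_{R_0}.
\end{equation}
\end{definition}

At a fixed time, \eqref{AF} is the usual decay condition under which the ADM mass is defined. Its uniformity in $t$ expresses the absence of radiation, since it fails for a wave such as $r^{-1}\sin(t-r)$. Nothing is assumed about the tube $r\le R_0$, which may contain any matter or black holes. Our first result is the following.

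\begin{theorem}\label{thm1}
Let $\g$ be uniformly asymptotically flat, with $\Ric(\g)=0$ in $\M_{R_0}$. Then there is $R_1=R_1(A,\si,R_0)$ such that $\g$ has a smooth time-like Killing vector-field $T=\pr_t+O_2(r^{-\si})$ in $\M_{R_1}$.
\end{theorem}

If $\g$ is periodic in $t$, or periodic up to a rotation as in a helically symmetric binary, then \eqref{AF} needs to be checked only over one period. The theorem applies equally to quasi-periodic and to irregular bounded motions. We remark that the results of \cite{AS} can be localized near spatial infinity, whereas we use \eqref{AF} for all $t$. For localized statements about non-radiating metrics, regularity of infinite order is expected in \cite{AS} to be necessary.

Our second theorem allows radiation. Let $I=\RRR$ or $I=(0,\infty)$, and consider a metric in the form of Bondi and Sachs \cite{BBM}, \cite{Sa},
\begin{equation}\label{bondi}
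\g=-fe^{2b}du^2-2e^{2b}du\,dr+r^2h_{AB}(d\omega^A-U^Adu)(d\omega^B-U^Bdu).
\end{equation}
Here $(u,r,\omega)\in I\times(R_0,\infty)\times\mathbb S^2$ and $\det h=\det\mathring h$, where $\mathring h$ is the round metric, with connection $\nabla$. Let $\Sc^{-\beta}$ be the class of smooth tensors $\phi$ on $\mathbb S^2$, depending on $(u,r)$, such that $r^\beta\pr_u^i(r\pr_r)^j\nabla^k\phi$ is bounded for all $i,j,k$.

\begin{definition}\label{defconf}
The metric \eqref{bondi} is confined if, for some $\delta>0$ and some $C,U_0,M\in\Sc^0$ independent of $r$,
\begin{equation}\label{conf}
\gamma:=(h-\mathring h,\;b,\;rU,\;f-1)\in r^{-1}(C,\,0,\,U_0,\,-2M)+\Sc^{-1-\delta}.
\end{equation}
Its Bondi mass is $\mathfrak M(u)=(4\pi)^{-1}\int_{\mathbb S^2}M(u,\omega)\,d\omega$.
\end{definition}

Only the radiation field is singled out in \eqref{conf}. The remainder may contain logarithms or fractional powers, or have no expansion at all. No decay in $u$ is assumed. The bounds on the $r\pr_r$ derivatives exclude a persistent flux of incoming waves.

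\begin{theorem}\label{thm2}
Let $\g$ be a confined metric with $\Ric(\g)=0$. There is $R_1$, depending only on $R_0$ and the bounds in Definition \ref{defconf}, with the following properties.

(i) If $I=\RRR$ and the Bondi mass is constant, then $\Lie_{\pr_u}\g=0$ for $r\geq R_1$.

(ii) If $I=(0,\infty)$ then, for all $i,j,k\geq0$,
\begin{equation*}
\lim_{u\to\infty}\ \sup_{r\geq R_1,\ \omega\in\mathbb S^2}|\pr_u^{i+1}(r\pr_r)^j\nabla^k\gamma|=0.
\end{equation*}
\end{theorem}

Thus all late-time limits of a confined system are stationary outside one fixed radius, whatever the size of the data and the nature of the source. We stress that the uniform bounds are hypotheses, and that $R_1$ may be larger than $R_0$. We can continue the Killing vector-field inwards under a convexity condition on null geodesics. Its continuation through a region with trapped null geodesics is not addressed here.

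The proofs are built on an idea of Ionescu and Klainerman \cite{IK}, which refines \cite{AIK}. One defines a candidate vector-field by an ordinary differential equation that every Killing vector-field satisfies. Its deformation tensor and a modified Lie derivative $W$ of the curvature then solve a closed system of transport and wave equations. In \cite{IK} these quantities vanish on one side of a hypersurface, and in \cite{AS} they vanish to infinite order at infinity. In our problem they are only known to decay at a fixed slow rate, and two further steps are needed. We first show that a nontrivial solution of the system is asymptotic to a nonzero time-independent multipole. This rests on a Carleman inequality whose weight is square integrable in time. We then show that such a multipole in $W$ would make the curvature drift along the candidate vector-field, in a way which \eqref{AF} forbids.

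Sections \ref{sec1} and \ref{sec2} contain the proofs of Theorems \ref{thm1} and \ref{thm2}. Section \ref{sec3} deals with the inward continuation. There we prove Theorem \ref{geon}, which rules out non-radiating vacuum geons under the convexity condition.

\section{Proof of Theorem \ref{thm1}}\label{sec1}

We increase $R_0$ whenever convenient, by an amount depending on $A$ and $\si$. In particular $R_0\geq16$ and $\g-\m$ is small. Our convention for the curvature is $[\D_a,\D_b]V_c=\R_{abcd}V^d$, and \eqref{AF} gives $\R=O_8(r^{-2-\si})$. Let
\begin{equation*}
s=\log r,\qquad L=r\pr_r=\pr_s,\qquad \ka=(\si-1/2)/2\in(0,1/4].
\end{equation*}

The candidate vector-field of \cite{IK} solves the Jacobi equation along a family of geodesics. We use the first order form of this equation, the Killing transport of Kostant \cite{Ko}. It makes sense along the integral curves of $L$, which are not geodesics, and we start it at infinity.

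\begin{lemma}\label{cand}
There are a vector-field $T=\pr_t+O_8(r^{-\si})$ and a $2$-form $F=O_8(r^{-1-\si})$ in $\M_{R_0}$ such that
\begin{equation}\label{transport}
L^a(\D_aT_b-F_{ab})=0,\qquad L^a(\D_aF_{bc}+\R_{adbc}T^d)=0.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cand}] For $T'=T-\pr_t$ the equations have the form
\begin{equation*}
\begin{split}
\pr_sT'&=O_8(r^{-\si})+O_8(r^{-\si})T'+O_8(r)F,\\
\pr_sF&=O_8(r^{-1-\si})+O_8(r^{-1-\si})T'+O_8(r^{-\si})F.
\end{split}
\end{equation*}
The operator $\phi\mapsto-\int_1^\infty\phi(t,\varrho x)\,d\varrho/\varrho$ inverts $\pr_s$. For $\beta>0$ it is bounded in the natural norm $\|\cdot\|_\beta$ of the class $O_8(r^{-\beta})$. For $R_0$ large the resulting integral equations define a contraction in the norm $\|T'\|_\si+R_0^{\si/2}\|F\|_{1+\si}$.
\end{proof}

\subsection{The wave-transport system}

Given a $2$-tensor $E$ and a covariant tensor $V$, let $(E\odot V)_{a_1\ldots a_k}=\sum_jE_{a_j}{}^cV_{a_1\ldots c\ldots a_k}$. We define
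\begin{equation*}
\begin{split}
&B_{ab}=\D_aT_b-F_{ab},\qquad P_{abc}=\D_aF_{bc}+\R_{adbc}T^d,\\
&\Lieh V=\D_TV+F\odot V=\Lie_TV-B\odot V,\qquad W=\Lieh\R.
\end{split}
\end{equation*}
Notice that $(\Lie_T\g)_{ab}=B_{ab}+B_{ba}$, so our goal is to prove that $B=0$. The next lemma is our version of the identities in \cite[Section 2.1]{IK}. We denote by $*$ any sum of contractions with $\g$.

\begin{lemma}\label{ident}
In $\M_{R_0}$ we have
\begin{align}
&\D_LB_{bc}+B_{ac}\D_bL^a=L^aP_{bac},\label{eqB}\\
&\D_LP_{bcd}+P_{acd}\D_bL^a=-L^aW_{abcd}-L^aB_b{}^e\R_{aecd},\label{eqP}\\
&\D^a\D_aW=\R*W+\D^2\R*B+\D\R*\D B+\D\R*P+\R*\D P.\label{eqW}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ident}] By the first Bianchi identity,
\begin{equation*}
\D_aB_{bc}-\D_bB_{ac}=(\R_{abcd}+\R_{adbc}-\R_{bdac})T^d-P_{abc}+P_{bac}=P_{bac}-P_{abc}.
\end{equation*}
By the second Bianchi identity,
\begin{equation*}
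\begin{split}
\D_aP_{bcd}-\D_bP_{acd}&=-F_c{}^e\R_{abed}-F_d{}^e\R_{abce}-T^e\D_e\R_{abcd}\\
&\quad-\D_aT^e\R_{ebcd}-\D_bT^e\R_{aecd}\\
&=-W_{abcd}-B_a{}^e\R_{ebcd}-B_b{}^e\R_{aecd}.
\end{split}
\end{equation*}
We contract both identities with $L^a$. Since $L^aB_{ab}=0$ and $L^aP_{abc}=0$ by \eqref{transport}, this gives \eqref{eqB} and \eqref{eqP}.

The operator $\Lieh$ is a derivation, and it commutes with metric contractions because $F$ is antisymmetric. The Ricci identity gives
\begin{equation*}
\D_a(\Lieh V)-(\Lieh\D V)_a=B_a{}^c\D_cV+P_a\odot V,
\end{equation*}
where $(P_a)_{bc}=P_{abc}$. We use this formula twice to commute $\Lieh$ with the vacuum identity $\D^a\D_a\R=\R*\R$, and obtain \eqref{eqW}.
\end{proof}

We now pass to components. From here on $\square_\g$ is the scalar wave operator, and $\MM(\ldots)$ denotes a linear combination of the components of its arguments, with coefficients $O_5(1)$.

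\begin{definition}\label{defadm}
A pair $(G,H)$ of vector-valued functions in $\M_{R_0}$ is admissible if $(G,H)=O_6(r^{-\beta_0})$ and
\begin{equation}\label{system}
\begin{cases}
r^2\square_\g G=r^{-\ka}\MM(G,r\pr G,H,r\pr H),\\
(\pr_s+D)H=\MM(G)+r^{-\ka}\MM(H),
\end{cases}
\end{equation}
where $D$ is a constant diagonal matrix with entries at most $d_0$, and $1\leq d_0<\beta_0-1/2$.
\end{definition}

\begin{proposition}\label{adm}
The pair $G=\R$, $H=0$ is admissible, with $\beta_0=2+\si$ and $d_0=1$. The pair $G=W$, $H=(r^{-1}P,r^{-2-\ka}B)$ is admissible, with $\beta_0=3+\si$ and $d_0=3+\ka$. The bounds on the coefficients depend only on $A$ and $\si$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{adm}] The Christoffel symbols are $O_9(r^{-1-\si})$, so the first claim follows from $\D^a\D_a\R=\R*\R$. By Lemma \ref{cand}, $(r^{-2}B,r^{-1}P,W)=O_7(r^{-3-\si})$. We have $\D_bL^a=\iota_b\delta_b^a+O_9(r^{-\si})$, where $\iota_0=0$ and $\iota_1=\iota_2=\iota_3=1$. With $H'=r^{-1}P$ and $H''=r^{-2-\ka}B$, Lemma \ref{ident} becomes
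\begin{equation*}
\begin{split}
(\pr_s+\iota_b+2+\ka)H''_{bc}&=r^{-\ka}\MM(H')+r^{-\si}\MM(H''),\\
(\pr_s+\iota_b+1)H'_{bcd}&=\MM(W)+r^{-\si}\MM(H')+r^{\ka-\si}\MM(H''),\\
r^2\square_\g W&=r^{-\si}\MM(W,r\pr W,H',r\pr H')+r^{\ka-\si}\MM(H'',r\pr H'').
\end{split}
\end{equation*}
It remains to note that $\si-\ka\geq\ka$ and $3+\si-1/2=3+2\ka$.
\end{proof}

\subsection{Weighted inequalities}

Let $X_0=r\pr_t$, $X_1=\pr_s$, and let $X_2,X_3,X_4$ be the standard rotations. Then $|X\phi|\approx r|\pr\phi|$ and $[X_1,X_0]=X_0$. In this subsection integrals, norms and inner products refer to the measure $dt\,ds\,d\omega$, for which the $X_i$ are skew-symmetric. We write $\langle y\rangle=(1+y^2)^{1/2}$.

\begin{proposition}\label{carl}
(a) Let $\nu_1\geq1$ and $\nu_2\geq0$. There are $R_*$ and $C$ such that
\begin{equation}\label{mor}
\|wX\phi\|\leq C\big(\|wr^2\square_\g\phi\|+\|w\phi\|\big),\qquad w=r^{\nu_1}\min(r,\rho)^{\nu_2}\langle t/r\rangle^{-5/8},
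\end{equation}
for all $\phi\in C_0^2(\M_{R_*})$ and all $\rho\geq1$.

(b) There are $R_*,\la_*,C$, depending only on $A,\si,R_0$, such that
\begin{equation}\label{car}
\la\|w\phi\|+\|wX\phi\|\leq C\|wr^2\square_\g\phi\|,\qquad w=r^\la e^{4\la r^{-1/2}}\langle t/r\rangle^{-5/8},
\end{equation}
for all $\phi\in C_0^2(\M_{R_*})$ and all $\la\in\mathbb N+1/4$ with $\la\geq\la_*$.
\end{proposition}

Convexified logarithmic weights, combined with the gaps in the spectrum of the sphere, are familiar in elliptic strong unique continuation, see \cite{KT}. The exponent $5/8$ has to meet two requirements. It is larger than $1/2$, so that
\begin{equation}\label{timeint}
\int_\RRR\langle t/r\rangle^{-5/4}dt\approx r.
\end{equation}
It is also smaller than $1$, so that at large distances $\pr_s\log w$ stays within a single gap.

\begin{proof}[Proof of Proposition \ref{carl}] We prove the two parts together, for real $\phi$. In case (a) we set $\la=1$ and let constants depend on $\nu_1,\nu_2$. Let $\eta\in(0,1)$ and $\ve=\eta+R_*^{1/2-\si}$. In case (b) we assume $\la\geq1/\ve$. The implicit constants below are independent of $\eta,R_*,\rho,\la$, and $\ve$ is fixed sufficiently small at the end.

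{\bf Step 1. The weight.} Let $y=t/r$, $z=\log\langle y\rangle$, and
\begin{equation*}
\psi=-(5/8)\Psi(z),\qquad\Psi(z)=\eta^{-1}\log(1+\eta e^{\eta z}).
\end{equation*}
We have $0\leq\Psi'\leq\min(1,\eta\langle y\rangle)$ and $\Psi''=\eta\Psi'(1-\Psi')$. On functions of $y$, $X_0=\pr_y$ and $X_1=-y\pr_y$. Thus $X_1z\in[-1,0]$, while $X_0z$, $X_iX_jz$ and $X_iX_jX_kz$ are $O(\langle y\rangle^{-1})$. Therefore
\begin{equation}\label{psi}
0\leq X_1\psi\leq5/8,\qquad|X_0\psi|+|X_iX_j\psi|+|X_iX_jX_k\psi|\lesssim\eta.
\end{equation}
We set $\varphi=\varphi_0(s)+\psi$, and define $\varphi_0$ and an auxiliary function $q$ by
\begin{equation*}
\begin{aligned}
&\text{(a)}&&\varphi_0=\nu_1s-\nu_2\eta^{-1}\log(e^{-\eta s}+\rho^{-\eta}),&&q=0;\\
&\text{(b)}&&\varphi_0=\la s+4\la e^{-s/2},&&q=\varphi_0''=\la r^{-1/2}.
\end{aligned}
\end{equation*}
For fixed $\eta$ the weights $e^\varphi$ and $w$ are comparable, uniformly in $\rho$ and $\la$, so we may replace $w$ by $e^\varphi$. Let $\theta=X_1\varphi-1/2$. In both cases
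\begin{equation}\label{theta}
\begin{gathered}
\theta\approx\la,\qquad|X_0\theta|+|X_1\theta-q|\lesssim\eta,\qquad|X_iX_j\theta|\lesssim\eta+q,\\
q\le\ve\la,\qquad q/\la\leq\ve q,\qquad \la r^{-\si}\leq\ve(1+q).
\end{gathered}
\end{equation}

{\bf Step 2. The commutator.} Let $\Lambda^2=1/4-X_2^2-X_3^2-X_4^2$, so that $\Lambda=\ell+1/2$ on spherical harmonics of degree $\ell$. By \eqref{AF},
\begin{equation*}
r^2\square_\g=-X_0^2+(X_1+1/2)^2-\Lambda^2+X_ik^{ij}X_j+O(r^{-\si})X,
\end{equation*}
with $k^{ij}=k^{ji}=O_3(r^{-\si})$. Let $v=e^\varphi\phi$ and $\NN=|Xv|+\la|v|$. Using \eqref{psi},
\begin{equation}\label{split}
e^\varphi r^2\square_\g\phi=Sv+\Ac v+O(\ve\NN),
\end{equation}
where
\begin{equation*}
\begin{split}
&S=-X_0^2+X_1^2-\Lambda^2+X_ik^{ij}X_j+\theta^2(1+k^{11}),\\
&\Ac=-2V-\dv V,\qquad V=\theta(X_1+k^{1j}X_j).
\end{split}
\end{equation*}
Write $S=X_ip^{ij}X_j+p$, where $p^{ij}=\mathrm{diag}(-1,1,1,1,1)+k^{ij}$ and $p=\theta^2(1+k^{11})-1/4$. Integration by parts gives
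\begin{equation*}
\langle Sv,\Ac v\rangle=\int\Big\{p^{ij}X_jv\big(2[X_i,V]v+(X_i\dv V)v\big)-V(p^{ij})X_ivX_jv+V(p)v^2\Big\}.
\end{equation*}
The terms of the integrand which contain $k$ are $O(\la r^{-\si}\NN^2)$. The others add up to
\begin{equation*}
\begin{split}
2\theta(X_0v)^2&+2(X_1\theta)\big((X_1v)^2+\theta^2v^2\big)-2(X_0\theta)X_0v\,X_1v\\
&+\big((X_1^2\theta)X_1v-(X_0X_1\theta)X_0v\big)v.
\end{split}
\end{equation*}
We introduce
\begin{equation*}
\II^2=\|Sv\|^2+\|\Ac v\|^2+\la\|X_0v\|^2+\la^2\int qv^2,\qquad\JJ^2=\int(1+q)\NN^2.
\end{equation*}
It follows from \eqref{theta} and \eqref{split} that
\begin{equation}\label{Ibound}
\II^2\lesssim\|e^\varphi r^2\square_\g\phi\|^2+\ve\JJ^2.
\end{equation}

{\bf Step 3. The other derivatives.} Since $|\dv V|\lesssim\la$, the definition of $\Ac$ shows that
\begin{equation}\label{radial}
\la\|X_1v\|^2\lesssim\II^2+\ve\JJ^2+\la\|v\|^2.
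\end{equation}
We integrate by parts in $\langle Sv,(1+q)v\rangle$ and use $|X_1q|\leq q$. The result is
\begin{equation*}
\begin{split}
\sum_{i=2}^4\int(1+q)(X_iv)^2&\lesssim\|Sv\|\,\|(1+q)v\|+\ve\JJ^2\\
&\quad+\int(1+q)\big((X_0v)^2+(X_1v)^2+\la^2v^2\big).
\end{split}
\end{equation*}
Since $1+q\lesssim\la$, we deduce that
\begin{equation}\label{Jbound}
\JJ^2\lesssim\II\JJ+\II^2+\ve\JJ^2+\la^2\|v\|^2.
\end{equation}
For $\ve$ small, \eqref{Ibound} and \eqref{Jbound} prove (a).

{\bf Step 4. The spectral gap.} In case (b) we still have to estimate the last term in \eqref{Jbound}. Let $\chi=\chi(q)\in[0,1]$ be a smooth cutoff, equal to $1$ for $q\leq1/32$ and to $0$ for $q\geq1/16$. Clearly $|X\chi|\lesssim1$ and $\la^2\int(1-\chi)v^2\lesssim\II^2$. On the support of $\chi$,
\begin{equation*}
X_1\varphi=\la-2q+X_1\psi\in[\la-1/8,\la+5/8],
\end{equation*}
and this interval is at distance $1/8$ from the integers.

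Let $\Sigma$ be the operator equal to $\mathrm{sgn}(\ell+1-\la)$ on spherical harmonics of degree $\ell$. It is unitary on $L^2(\mathbb S^2)$ and commutes with all the $X_i$. On these harmonics $\Lambda-\theta=\ell+1-X_1\varphi$. Hence $\Sigma(\Lambda^2-\theta^2)\geq\theta/8$ on each sphere in the support of $\chi$. We integrate by parts in $-\la\langle Sv,\chi\Sigma v\rangle$ to find
\begin{equation*}
\la^2\int\chi v^2\lesssim\la\|Sv\|\,\|v\|+\la\big(\|X_0v\|^2+\|X_1v\|^2+\|v\|^2\big)+\int\la r^{-\si}\NN^2.
\end{equation*}
Now $\la\|v\|^2\leq\ve\JJ^2$. Using also \eqref{theta} and \eqref{radial}, we obtain $\la^2\|v\|^2\lesssim\II\JJ+\II^2+\ve\JJ^2$. Thus \eqref{Jbound} gives $\JJ\lesssim\II$, and (b) follows from \eqref{Ibound}.
\end{proof}

For the transport equations we use a simpler inequality. If $w$ is a locally Lipschitz weight and $\pr_s\log w-D\geq c>0$, then
\begin{equation}\label{hardy}
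c\|w\phi\|\leq\|w(\pr_s+D)\phi\|.
\end{equation}
Indeed, $-\langle w(\pr_s+D)\phi,w\phi\rangle=\langle(\pr_s\log w-D)w\phi,w\phi\rangle$.

The inequalities \eqref{mor}, \eqref{car} and \eqref{hardy} remain valid for functions whose support in $\M_{R_*}$ is not compact, provided that all the norms involved are finite. To see this we use cutoffs of the form $\chi((t^2+r^2)/j^2)$, $j\to\infty$, whose $X$-derivatives are uniformly bounded.

\subsection{Asymptotics of admissible pairs}

The aim of this subsection is the following alternative.

\begin{proposition}\label{dich}
There is $R_1$, depending only on $A,\si,R_0,d_0$ and the bounds on the coefficients in \eqref{system}, such that an admissible pair has one of the following two properties.

(i) $G=0$ and $H=0$ in $\M_{R_1}$.

(ii) There are an integer $N\geq\beta_0$, a number $\ep>0$, and a smooth function $\mathring G\not\equiv0$ in $\RRR^3\setminus\{0\}$, homogeneous of degree $-N$, such that
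\begin{equation*}
G(t,x)=\mathring G(x)+O(r^{-N-\ep}),\qquad(G,H)=O_2(r^{-\beta})\ \text{ for all }\beta<N.
\end{equation*}
\end{proposition}

We need two lemmas. The first shows that improved decay of $G$ passes to its derivatives. This is why a fixed number of derivatives suffices in \eqref{AF}.

\begin{lemma}\label{reg}
If $(G,H)$ is admissible and $G=O(r^{-\beta})$, then $(G,H)=O_2(r^{-\beta'})$ for all $\beta'<\beta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{reg}] We may assume $\beta'\geq\beta_0$. Let $w$ be the weight in \eqref{mor}, with $\nu_1\in(d_0,\beta_0-1/2)$ and $\nu_1+\nu_2=\beta'-1/2$. For $R$ large let $\chi(r)$ be a cutoff supported in $r>R$ and equal to $1$ for $r\geq2R$. We set
\begin{equation}\label{norms}
\GG_j=\|wr^j\pr^j(\chi G)\|,\qquad\HH_j=\|wr^j\pr^j(\chi H)\|,
\end{equation}
and $E=\sum_{j\leq5}(\GG_j+\HH_j)$. By \eqref{timeint} and the choice of $\nu_1$, $E$ is finite for each $\rho$.

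We commute the first equation in \eqref{system} with $\pr^\alpha$, $|\alpha|=j\leq4$. We have
\begin{equation*}
r^{j+2}\big|[\square_\g,\pr^\alpha]\phi\big|\lesssim r^{-\si}\sum_{i\leq j+1}r^i|\pr^i\phi|.
\end{equation*}
Hence \eqref{mor}, with $\nu_1+j$ in place of $\nu_1$, gives
\begin{equation*}
\GG_{j+1}\lesssim\GG_j+R^{-\ka}E+C_R.
\end{equation*}
Here $C_R$ accounts for the derivatives of $\chi$ and is independent of $\rho$. The implicit constant is independent of both $R$ and $\rho$.

For $|\alpha|=j\leq5$ we have $\pr^\alpha\pr_s=(\pr_s+j')\pr^\alpha$, where $j'\leq j$ is the number of spatial derivatives. Moreover $\pr_s\log(wr^j)\geq\nu_1+j$. Thus \eqref{hardy} gives
\begin{equation}\label{Hbound}
\HH_j\lesssim\sum_{i\leq j}\GG_i+R^{-\ka}E+C_R.
\end{equation}
For $R$ large it follows that $E\lesssim\GG_0+C_R$. Since $\beta'<\beta$, the right-hand side stays bounded as $\rho\to\infty$. We let $\rho\to\infty$ and apply the embedding $H^5\subset C^2$ on the sets $\{|t|<r_0,\ r_0<r<2r_0\}$, rescaled to unit size. These sets have measure comparable to $r_0$, so we obtain the desired bound at $t=0$. The hypotheses are invariant under translations in $t$, so the bound is uniform.
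\end{proof}

The second lemma concerns the flat wave operator. The pairings $\langle f,w[a,Y]\rangle$ in its proof are, in dual form, the radiative multipole moments of \cite{BD}.

\begin{lemma}\label{flat}
Assume that $1<\beta<\gamma<\beta+1$, $\gamma\notin\mathbb Z$, and let $N=\lfloor\gamma\rfloor$. If $\phi=O_2(r^{-\beta})$ and $\square_\m\phi=O(r^{-\gamma-2})$ in $\M_{R_0}$, then
\begin{equation*}
\phi(t,x)=\mathring\phi(x)+O\big(r^{-\beta-(\gamma-\beta)/(2N)}\big),
\end{equation*}
where $\mathring\phi$ is smooth in $\RRR^3\setminus\{0\}$ and homogeneous of degree $-N$, possibly zero.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{flat}] After multiplying by a cutoff in $r$ we may assume that $\phi\in C^2(\RRR^{1+3})$. Let $f=-\square_\m\phi$. In this proof $\langle\cdot,\cdot\rangle$ refers to the Lebesgue measure in $\RRR^{1+3}$. We use Kirchhoff's formula with initial time tending to $-\infty$. The contribution of the initial data tends to zero, because $|\phi|+r|\pr\phi|=O(r^{-\beta})$. Therefore
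\begin{equation}\label{kirch}
\phi(t,x)=\int_{\RRR^3}\frac{f(t-|x-y|,y)}{4\pi|x-y|}\,dy.
\end{equation}

{\bf Step 1. The moments of $f$.} Given $a\in C_0^\infty(\RRR)$ and a homogeneous harmonic polynomial $Y$ of degree $\ell\leq N-1$, let
\begin{equation*}
w[a,Y](t,y)=Y(y)\int_{\mathbb S^{2\ell+2}}a(t-y\cdot\zeta)\,d\zeta.
\end{equation*}
Here $\RRR^3\subseteq\RRR^{2\ell+3}$ and $d\zeta$ is the invariant probability measure. The integral is a radial wave in $2\ell+3$ space dimensions, so $\square_\m w[a,Y]=0$. We have
\begin{equation}\label{wint}
\int w[a,Y]\,dt=Y(y)\int a,\qquad\int|w[a,Y]|\,dt\leq|Y(y)|\,\|a\|_{L^1}.
\end{equation}
Since $\ell+1<\gamma$, the integral $\langle f,w[a,Y]\rangle$ converges absolutely. Let $\chi_\varrho(y)=\chi(y/\varrho)$, with $\chi\in C_0^\infty$ equal to $1$ near $0$. Then
\begin{equation*}
\langle\chi_\varrho f,w[a,Y]\rangle=\langle[\Delta,\chi_\varrho]\phi,w[a,Y]\rangle=O(\varrho^{\ell+1-\beta}).
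\end{equation*}
Since $N-1<\beta$, this tends to zero as $\varrho\to\infty$ if $\ell\leq N-2$. If $\ell=N-1$ and $\int a=0$, then $a$ is the derivative of a function in $C_0^\infty$. We move this derivative to $\phi$, which gains a factor $\varrho^{-1}$, and the limit is again zero. Thus there is a linear functional $Q$ such that
\begin{equation}\label{moments}
\langle f,w[a,Y]\rangle=
\begin{cases}0&\text{ if }\ell\leq N-2,\\ Q(Y)\int a&\text{ if }\ell=N-1.\end{cases}
\end{equation}

{\bf Step 2. Expansion of the kernel.} Fix $\xi\in C_0^\infty(\RRR)$ with $\int\xi=1$, and let $\xi_\ve(t)=\ve^{-1}\xi(t/\ve)$, $0<\ve\leq1$. For $|x|=1$ let
\begin{equation*}
K(t,y)=\frac{\xi_\ve(t+|x-y|)}{4\pi|x-y|},
\end{equation*}
which solves the wave equation for $|y|<1$. If the Taylor series in $y$ of a solution starts in degree $\ell$, for all $t$, then its term of degree $\ell$ is harmonic. This term can be removed by subtracting functions $w[a_Y,Y]$, with $Y$ in a fixed basis of the harmonic polynomials of degree $\ell$. We do this successively for $\ell=0,\ldots,N-1$ and obtain
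\begin{equation*}
K=\sum_Yw[a_Y,Y]+K',
\end{equation*}
where $K'$ vanishes to order $N$ at $y=0$. Each $a_Y$ is a fixed linear combination of the functions $\pr^\alpha K(t,0)$, $|\alpha|\leq N-1$. Hence $\|a_Y^{(j)}\|_{L^1}\lesssim\ve^{1-N-j}$. Taylor's formula and \eqref{wint} give
\begin{equation}\label{Kprime}
\int|K'(t,y)|\,dt\lesssim\ve^{1-2N}
\begin{cases}|y|^N&\text{ if }|y|\leq1/2,\\ |y|^{N-1}+|x-y|^{-1}&\text{ if }|y|\geq1/2.\end{cases}
\end{equation}
Integrating the decomposition in $t$, we also see that $\sum_{\deg Y=N-1}Y\int a_Y$ is the term $Y_x$ of degree $N-1$ in the Taylor series of $y\mapsto(4\pi|x-y|)^{-1}$. The polynomial $Y_x$ is defined for all $x\neq0$, and $\mathring\phi(x):=Q(Y_x)$ is smooth and homogeneous of degree $-N$.

{\bf Step 3. Rescaling.} Let $\phi_\rho(t,y)=\phi(t_0+\rho t,\rho y)$, with $\rho$ large, and $f_\rho=-\square_\m\phi_\rho$. Then $|f_\rho|\lesssim\rho^{-\gamma}|y|^{-\gamma-2}$, and $f_\rho$ satisfies \eqref{moments} with $\rho^{-N}Q$ in place of $Q$. Since $N<\gamma<N+1$, the formulas \eqref{kirch} and \eqref{Kprime} show that
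\begin{equation*}
\int\xi_\ve(t)\phi_\rho(t,x)\,dt=\langle f_\rho,K\rangle=\rho^{-N}\mathring\phi(x)+O(\ve^{1-2N}\rho^{-\gamma}).
\end{equation*}
The left-hand side equals $\phi(t_0,\rho x)+O(\ve\rho^{-\beta})$. We conclude by taking $\ve=\rho^{-(\gamma-\beta)/(2N)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dich}] Let $\beta_*=\sup\{\beta:G=O(r^{-\beta})\}\geq\beta_0$. By Lemma \ref{reg}, $(G,H)=O_2(r^{-\beta})$ for all $\beta<\beta_*$.

Assume first that $\beta_*=\infty$. We define $\GG_j,\HH_j$ by \eqref{norms}, now with the weight in \eqref{car}, and let $E=\sum_{j\leq1}(\GG_j+\HH_j)<\infty$. Recall that $w=e^{\varphi_0(s)}\langle t/r\rangle^{-5/8}$, where $\varphi_0'\geq\la/2$ for $r\geq16$. We apply \eqref{car} to $\chi G$, and \eqref{hardy} to $\chi H$ and $\pr(\chi H)$ as in \eqref{Hbound}. In view of \eqref{timeint} this gives
\begin{equation*}
E\leq CR^{-\ka}E+C_Re^{\varphi_0(\log2R)}
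\end{equation*}
for all large $\la\in\mathbb N+1/4$. Here $C$ depends only on the quantities listed in the proposition, and $C_R$ is independent of $\la$. We fix $R\geq R_*$ with $CR^{-\ka}\leq1/2$. For $r\geq4R$ we have $\varphi_0(\log r)-\varphi_0(\log2R)\geq(\la/2)\log2$. Letting $\la\to\infty$ we obtain (i), with $R_1=4R$.

Assume now that $\beta_*<\infty$. By \eqref{system} and \eqref{AF}, $\square_\m G=O(r^{-\beta-2-\ka})$ for all $\beta<\beta_*$. Fix a non-integer $\gamma\in(\beta_*,\beta_*+\ka)$ and apply Lemma \ref{flat}, with $\beta$ sufficiently close to $\beta_*$. We get $G=\mathring G+O(r^{-\beta_*-\ep})$ for some $\ep>0$, with $\mathring G$ homogeneous of degree $-N$. If $\mathring G\equiv0$ or $N>\beta_*$, then $G$ decays at a rate larger than $\beta_*$. If $\mathring G\not\equiv0$ and $N<\beta_*$, then $G$ does not decay faster than $r^{-N}$. Both contradict the definition of $\beta_*$. Hence $\mathring G\not\equiv0$ and $N=\beta_*$, which is (ii).
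\end{proof}

\subsection{Vanishing of the leading multipole}

Alternative (ii) cannot be excluded on the basis of \eqref{system} alone, since it holds for the curvature of the Schwarzschild metric. We have to use the fact that $W$ is essentially the derivative along $T$ of a bounded tensor. The difficulty is that the orbits of $T$ may move in space during the very long time needed to detect a multipole of high order.

\begin{proof}[Proof of Theorem \ref{thm1}] We apply Proposition \ref{dich} to the second pair in Proposition \ref{adm}. In case (i), $B=0$ in $\M_{R_1}$. Then $T$ is a Killing vector-field there, hence smooth, and it is time-like if $R_1$ is large. It remains to rule out case (ii).

In that case $\R$ does not vanish identically near infinity, so (ii) holds also for the first pair. Thus, for some $\ep\in(0,1/2]$ and some integers $n\geq3$ and $N$,
\begin{equation}\label{lead}
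\R=\mathring\R(x)+O(r^{-n-\ep}),\qquad W=\mathring W(x)+O(r^{-N-\ep}).
\end{equation}
Here $\mathring\R$ and $\mathring W$ are nonzero and homogeneous of degrees $-n$ and $-N$. Since $\R=O_2(r^{-\beta})$ for all $\beta<n$, the definition of $W$ shows that $N\geq n+1$. Since $\ka\leq1/4$, we also have $B=O_2(r^{5/2-N})$. Let $\Gamma$ denote the Christoffel symbols. The tensor $\Lie_T\Gamma$ is linear in $\D(\Lie_T\g)$, and $\Lie_T\R=W+B\odot\R$. Therefore
\begin{equation}\label{lie}
\Lie_T\Gamma=O(r^{3/2-N}),\qquad\Lie_T\R=\mathring W+O(r^{-N-\ep}).
\end{equation}

Let $\Phi_\tau$ be the flow of $T$. We denote by $x+y_\tau(x)$ the spatial part of $\Phi_\tau(0,x)$, and by $J_\tau(x)$ the $4\times4$ Jacobian matrix of $\Phi_\tau$ at $(0,x)$. For $\rho$ large let $x_\rho=(\rho,0,0)$. Let $[0,\bar\tau]$ be the largest interval on which, for all $|x|\geq\rho$, the flow is defined and
\begin{gather}
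|y_\tau(x)|\leq|x|/2,\qquad|J_\tau(x)-\mathrm{Id}|\leq1/2,\label{boot1}\\
\tau\leq\rho^{N-n-\ep/2},\qquad|y_\tau(x_\rho)|\leq\rho^{1-\ep/2}.\label{boot2}
\end{gather}
On this interval Lemma \ref{cand} gives
\begin{equation}\label{speed}
\pr_\tau y_\tau(x)=O(|x|^{-\si}),\qquad\pr_\tau J_\tau(x)=O(|x|^{-1-\si}).
\end{equation}
In particular $\bar\tau>0$, and $J_\tau(x)\to\mathrm{Id}$ as $|x|\to\infty$ for fixed $\tau$.

We first improve \eqref{boot1}. Since $\tau\leq|x|^{N-3}$, \eqref{lie} shows that, at $(0,x)$,
\begin{equation*}
\Phi_\tau^*\Gamma-\Gamma=\int_0^\tau\Phi_{\tau'}^*(\Lie_T\Gamma)\,d\tau'=O(|x|^{-3/2}).
\end{equation*}
We combine this with $\Gamma=O(r^{-3/2})$ and the transformation law
\begin{equation*}
J^d_c(\Phi_\tau^*\Gamma)^c_{ab}=\pr_a\pr_b\Phi_\tau^d+(\Gamma^d_{ce}\circ\Phi_\tau)J^c_aJ^e_b,
\end{equation*}
and obtain $\pr_xJ_\tau=O(|x|^{-3/2})$. We integrate once from infinity, and then once more from $x_\rho$ within $\{|x|\geq\rho\}$. Thus, uniformly in $\rho$ and $\tau$,
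\begin{equation}\label{rigid}
J_\tau(x)=\mathrm{Id}+O(|x|^{-1/2}),\qquad y_\tau(x)=y_\tau(x_\rho)+O(|x|^{1/2}).
\end{equation}
For $\rho$ large, \eqref{boot1} therefore holds with $1/4$ in place of $1/2$. In view of \eqref{speed}, one of the inequalities \eqref{boot2} must be an equality at $\tau=\bar\tau$.

We now evaluate the identity $\Phi_{\bar\tau}^*\R-\R=\int_0^{\bar\tau}\Phi_\tau^*(\Lie_T\R)\,d\tau$ at the points $(0,x)$ with $\rho\leq|x|\leq2\rho$. We use \eqref{lead}, \eqref{lie}, \eqref{boot2}, \eqref{rigid} and Taylor's formula. The left-hand side is
\begin{equation*}
\mathring\R(x+y_{\bar\tau}(x))-\mathring\R(x)+O(\rho^{-n-\ep})=y_{\bar\tau}(x_\rho)\cdot\pr_x\mathring\R(x)+O(\rho^{-n-\ep}).
\end{equation*}
The right-hand side is
\begin{equation*}
\bar\tau\mathring W(x)+O(\bar\tau\rho^{-N-\ep/2})=\bar\tau\mathring W(x)+O(\rho^{-n-\ep}).
\end{equation*}
Along a sequence $\rho\to\infty$ we have $\rho^{\ep/2-1}y_{\bar\tau}(x_\rho)\to\hat y$ and $\rho^{n-N+\ep/2}\bar\tau\to\hat\tau$. We multiply both sides by $\rho^{n+\ep/2}$, rescale $x$, and pass to the limit. This gives
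\begin{equation}\label{final}
\hat y\cdot\pr_x\mathring\R=\hat\tau\mathring W\quad\text{ for }1\leq|x|\leq2,\qquad\max(|\hat y|,\hat\tau)=1.
\end{equation}

If $N=n+1$ then $|y_{\bar\tau}(x_\rho)|\lesssim\rho^{1-\ep/2-\si}$ by \eqref{speed}. Hence $\hat y=0$, $\hat\tau=1$ and $\mathring W\equiv0$, a contradiction. If $N>n+1$ then the two sides of \eqref{final} have different homogeneities, so both vanish in $\RRR^3\setminus\{0\}$. Hence $\hat\tau=0$ and $|\hat y|=1$. Then $\mathring\R$ is constant along the lines parallel to $\hat y$ which miss the origin. Since it tends to zero at infinity, $\mathring\R\equiv0$. This is again a contradiction, and the theorem is proved.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec2}

We proceed in three steps. We first isolate the terms of the vacuum equations which contain $u$-derivatives. We use them to show that, in the absence of radiation, each $u$-derivative gains a power of $r$, so that Theorem \ref{thm1} applies. Part (ii) then follows by compactness, as in LaSalle's invariance principle, with the Bondi mass as the Lyapunov function. We increase $R_0$ so that $\gamma$ is small.

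\subsection{The equations in Bondi coordinates}

A dot denotes $\pr_u$, and $\pr_r$ is now taken at fixed $u$. The letter $Z$ denotes $r\pr_r$ or a rotation, and $\dv$ is the divergence on the round sphere. We identify tensors on $\mathbb S^2\subset\RRR^3$ with their Cartesian components. We write $\EE$ for any finite sum of terms
\begin{equation*}
r^{-2}a\,Z^{\leq2}\gamma\qquad\text{ or }\qquad r^{-1}a\,Z^{\leq1}\gamma\,Z^{\leq1}\dot\gamma,
\end{equation*}
where $a$ is a smooth function of $(\omega,\gamma,Z\gamma)$. The following is a schematic form of the equations in \cite{BBM}, \cite{Sa}.

\begin{lemma}\label{hier}
If the metric \eqref{bondi} is Ricci flat then
\begin{equation}\label{hierarchy}
\begin{split}
&\pr_r\dot b=\EE,\qquad r^{-1}\pr_r(r\dot h)=\EE,\qquad r\pr_r\dot U=r^{-1}(\dv\dot h-2\nabla\dot b)+\EE,\\
&r^{-1}\dot f=2(\pr_r+r^{-1})\dot b+\dv\dot U+\tfrac14|\dot h|_h^2+\EE.
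\end{split}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{hier}] Let $t=u+r$ and $x=r\omega$. In these coordinates the components of $\g-\m$ are smooth functions of $(\omega,\gamma)$ which vanish for $\gamma=0$. Moreover
\begin{equation}\label{deriv}
\pr_\mu=-k_\mu\pr_u+\bar\pr_\mu,\qquad k_\mu=(-1,\omega),
\end{equation}
where $\bar\pr_0=0$, and $\bar\pr_i$, the derivative at fixed $u$, is a combination of the fields $r^{-1}Z$. We sort the terms of $\Ric$ according to the total number of $u$-derivatives. Those with none are of type $\EE$.

The terms with two $u$-derivatives form the Ricci tensor of the metric obtained by freezing $(r,\omega)$ in the coefficients of \eqref{bondi}. In this metric we can remove $f$ and $U$ by $u$-dependent translations of $r$ and $\omega^A$, and $b$ by a reparametrization $\tilde u$ of $u$. What is left is a plane wave in Rosen form, with Ricci tensor
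\begin{equation*}
-\Big(\tfrac12\pr_{\tilde u}^2\log\det h+\tfrac14|\pr_{\tilde u}h|_h^2\Big)d\tilde u^2=-\tfrac14|\dot h|_h^2\,du^2.
\end{equation*}

The terms with one $u$-derivative agree, modulo $\EE$, with their linearization at $\gamma=0$. Since $h^{AB}\dot h_{AB}=0$, in computing them we may treat $h-\mathring h$ as traceless. We use the frame $\pr_t,k,e_A$, where $k^\mu=(1,\omega)$ and the $e_A$ are Euclidean orthonormal vectors tangent to the spheres. The linearization $p$ of $\g-\m$ is given by
\begin{equation*}
p_{\mu\nu}k^\nu=2bk_\mu,\quad p_{AB}=(h-\mathring h)_{AB},\quad p_{tA}=-rU_A,\quad p_{tt}=1-f-2b,
\end{equation*}
and $\mathrm{tr}\,p=4b$. The $u$-derivatives cancel in
\begin{equation*}
\Xi_\nu:=\pr^\mu p_{\mu\nu}-\tfrac12\pr_\nu\mathrm{tr}\,p=\bar\pr^ip_{i\nu}-2\bar\pr_\nu b,
\end{equation*}
and we find
\begin{equation*}
\begin{split}
&\Xi_k=4r^{-1}b,\qquad\Xi_t=(\pr_r+2r^{-1})(f-1)-\dv U,\\
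&\Xi_A=(\pr_r+3r^{-1})(rU_A)+r^{-1}(\dv h-2\nabla b)_A.
\end{split}
\end{equation*}
The linearization of $2\Ric_{\mu\nu}$ is $\pr_\mu\Xi_\nu+\pr_\nu\Xi_\mu-\square_\m p_{\mu\nu}$. Its part with one $u$-derivative is
\begin{equation*}
2(\pr_r+r^{-1})\dot p_{\mu\nu}-k_\mu\dot\Xi_\nu-k_\nu\dot\Xi_\mu.
\end{equation*}
The components $tk$, $AB$, $tA$ and $tt$ give the four equations \eqref{hierarchy}, in this order.
\end{proof}

For a confined metric $\EE\in\Sc^{-3}$. We multiply the last equation in \eqref{hierarchy} by $r^2$ and let $r\to\infty$, which gives $-2\dot M=\dv\dot U_0+\frac14|\dot C|^2$. Thus the classical mass loss formula holds in our class,
\begin{equation}\label{loss}
\dot{\mathfrak M}(u)=-\frac1{32\pi}\int_{\mathbb S^2}|\dot C|^2\,d\omega.
\end{equation}

\begin{lemma}\label{gain}
If $\g$ is confined and Ricci flat, and $\dot C=0$, then $\pr_u^j\gamma\in\Sc^{-1-j}$ for all $j\geq0$. The bounds depend only on $R_0$ and those in Definition \ref{defconf}.
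\end{lemma}

\begin{proof}[Proof of Lemma \ref{gain}] The claim holds for $j=0$. Assume that it holds up to order $j$. Since $\pr_u$ preserves each class $\Sc^{-\beta}$, we also have $\pr_u^{j+1}\gamma\in\Sc^{-1-j}$. By the Leibniz rule, $\pr_u^j\EE\in\Sc^{-3-j}$.

We apply $\pr_u^j$ to \eqref{hierarchy}. The quantities $\pr_u^{j+1}b$, $r\pr_u^{j+1}h$ and $\pr_u^{j+1}U$ tend to zero as $r\to\infty$, the second one because $\dot C=0$. We integrate the first three equations from infinity, one after the other. This shows that $\pr_u^{j+1}b$, $\pr_u^{j+1}h$ and $r\pr_u^{j+1}U$ belong to $\Sc^{-2-j}$. The last equation then gives $\pr_u^{j+1}f\in\Sc^{-2-j}$.
\end{proof}

\subsection{Stationarity and late-time limits}

\begin{proof}[Proof of Theorem \ref{thm2}] (i) By \eqref{loss}, $\dot C=0$. Lemma \ref{gain} and \eqref{deriv} show that $\g-\m=O_{10}(r^{-1})$ in the coordinates $(t,x)$. Theorem \ref{thm1} provides a Killing vector-field $T=\pr_t+O(r^{-1})$ in $\M_{R_1}$, with $R_1$ as in the statement.

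We check that $T=\pr_u$. In Bondi coordinates $T^u\to1$ and $T^A\to0$ as $r\to\infty$. The equation $(\Lie_T\g)_{rr}=0$ reads $\pr_rT^u=0$, so $T^u=1$. The equation $(\Lie_T\g)_{rA}=0$ then reads $\pr_rT^A=0$, so $T^A=0$. Finally,
\begin{equation*}
0=r^{-2}h^{AB}(\Lie_T\g)_{AB}=T\big(\log(r^4\det h)\big)=4T^r/r.
\end{equation*}

(ii) Since $\mathfrak M$ is bounded, \eqref{loss} shows that $\int_0^\infty\int_{\mathbb S^2}|\dot C|^2\,d\omega\,du<\infty$. Let $u_n\to\infty$. By the Arzel\`a--Ascoli theorem, a subsequence of the translates $(\gamma,C,U_0,M)(u_n+\cdot)$ converges smoothly on compact sets. The limit defines a confined Ricci flat metric with $I=\RRR$, with the same bounds, and with $\dot C=0$. Its Bondi mass is constant by \eqref{loss}. By (i) it is independent of $u$ for $r\geq R_1$, where $R_1$ does not depend on the sequence.

It follows that $\pr_u^{i+1}(r\pr_r)^j\nabla^k\gamma\to0$ as $u\to\infty$, uniformly for $r$ in compact subsets of $[R_1,\infty)$. These functions are $O(r^{-1})$ uniformly in $u$, so the convergence is uniform for $r\geq R_1$.
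\end{proof}

\section{Extension towards the interior}\label{sec3}

\subsection{A criterion for continuation}

We say that the cylinders are uniformly pseudo-convex in a region if there is $A_1\geq1$ with the following two properties. First, $|\g^{-1}|+\sum_{j\leq6}|\pr^j\g|\leq A_1$ in the region. Second, at each of its points there is $\mu\in[-A_1,A_1]$ such that
\begin{equation}\label{convex}
\D^2r(X,X)+\mu\g(X,X)+A_1|X(r)|^2\geq A_1^{-1}|X|^2\qquad\text{ for all vectors }X.
\end{equation}
This is a quantitative way of saying that null geodesics tangent to a cylinder $r=\mathrm{const}$ bend outwards. It requires no smallness. In the Schwarzschild metric of mass $m$ it holds on compact intervals of the area radius in $(3m,\infty)$.

We use the following result of Ionescu and Klainerman, see \cite[Theorem 1.2]{IK} and its quantitative form in \cite[Section 2.2]{IK}. \emph{Let $\g$ be smooth and Ricci flat near a point $p$, let $f$ be smooth with $f(p)=0$ and $df(p)\neq0$, and assume that}
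\begin{equation*}
(\mu\g-\D^2f)(X,X)+A_1|X(f)|^2\geq A_1^{-1}|X|^2\qquad\text{ at }p
\end{equation*}
\emph{for some $|\mu|\le A_1$ and all $X$. Then a Killing vector-field in $\{f<0\}$ extends to a neighborhood of $p$. The size of the neighborhood depends only on $A_1$, the size of the chart, a lower bound for $|df(p)|$, and bounds for $\g^{-1}$, for $\g$ in $C^6$ and for $f$ in $C^4$.}

\begin{proposition}\label{inward}
In the setting of Theorem \ref{thm1}, assume that $\g$ is defined and Ricci flat in $\M_{r_0}$, for some $r_0\in[0,R_1)$. Assume that the cylinders are uniformly pseudo-convex in $\{r_1\leq r\leq R_1+1\}$ for each $r_1>r_0$. Then $T$ extends to a Killing vector-field in $\M_{r_0}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{inward}] Let $R$ be the infimum of the radii $R'\geq r_0$ such that $T$ extends to $\M_{R'}$. A Killing vector-field on a connected open set is determined by its restriction to any nonempty open subset, so $T$ extends to $\M_R$.

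Assume that $R>r_0$, and apply the result above with $f=R-r$ at each point of the cylinder $r=R$. We obtain extensions to sets $\{|r-R|<\delta,\ (t,\omega)\in\mathcal V\}$, where the small balls $\mathcal V$ cover $\RRR\times\mathbb S^2$ and $\delta>0$ is independent of the point. Each component of the intersection of two such sets meets $\M_R$, so the extensions agree. Thus $T$ extends to $\M_{R-\delta}$, a contradiction.
\end{proof}

\subsection{Non-existence of geons}

Our last theorem states that gravitational waves cannot hold themselves together for all time without radiating, as long as the convexity condition is satisfied.

\begin{theorem}\label{geon}
Let $\g$ be a smooth Ricci flat Lorentz metric in $\RRR\times\RRR^3$, with space-like slices $t=\mathrm{const}$, which is uniformly asymptotically flat in some $\M_{R_0}$. Assume that the cylinders are uniformly pseudo-convex in $\{r_1\leq r\leq r_2\}$ whenever $0<r_1<r_2<\infty$. Then $\g$ is flat.
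\end{theorem}

\begin{proof}[Proof of Theorem \ref{geon}] By Theorem \ref{thm1} and Proposition \ref{inward}, $T$ is a Killing vector-field in $\{r>0\}$. Let $F=\D T$ and fix a slice $t=t_0$, with induced metric $\bar g$. Along radial lines, \eqref{transport} is a linear system in the variable $r$ whose coefficients are bounded near $r=0$. Hence $F$ stays bounded as $r\to0$. In vacuum the dual form ${}^*F$ is closed, so its integral over each sphere $\{t=t_0,\ |x|=r\}$ is zero.

We now use the equality of the Komar and ADM masses \cite{Be}, which we check at our rate of decay. The vanishing of the integrals of ${}^*F$ gives $\int_{\mathbb S^2}F_{0j}\omega^j\,d\omega=O_1(r^{-1-2\si})$. The identity $P=0$ and the Gauss equation give
\begin{equation*}
\pr_iF_{0j}=\R_{0i0j}+O(r^{-2-2\si})=\mathrm{Ric}(\bar g)_{ij}+O(r^{-2-2\si}),
\end{equation*}
and the scalar curvature of $\bar g$ is $O(r^{-2-2\si})$. Hence the Einstein tensor $\bar G$ of $\bar g$ satisfies $\int_{\mathbb S^2}\bar G_{ij}\omega^i\omega^j\,d\omega=O(r^{-2-2\si})$. For $\si>1/2$ and integrable scalar curvature, the ADM energy equals
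\begin{equation*}
-\frac1{8\pi}\lim_{r\to\infty}r^3\int_{\mathbb S^2}\bar G_{ij}\omega^i\omega^j\,d\omega,
\end{equation*}
see \cite{MT}. It is therefore zero.

By the rigidity part of the positive energy theorem \cite{SY}, \cite{Wi}, in the form proved in \cite{BC}, complete vacuum initial data on $\RRR^3$ with the decay \eqref{AF} and zero ADM energy are induced on a hypersurface of Minkowski space. In vacuum the data determine $\R$ along the slice, by the Gauss and Codazzi equations. Thus $\R=0$ at $t=t_0$, and $t_0$ is arbitrary.
\end{proof}

\end{document}
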